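\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\NN{{\mathbb N}}
\def\cO{{\mathcal O}}
\def\cJ{{\mathcal J}}
\def\cH{{\mathcal H}}
\def\tY{\widetilde{Y}}
\def\tF{\widetilde{F}}
\def\tU{\widetilde{U}}
\def\delbar{\overline{\partial}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Riemann's inequality and large fundamental groups]{Varieties with generically large fundamental group satisfy Riemann's inequality}
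\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal quantitative form of the non-vanishing theorem of Koll\'ar and Takayama: on a projective $n$-fold $X$ with generically large fundamental group, every big line bundle $L$ satisfies $h^0(K_X+L)\geq \vol(L)/n!$. This is a special case of an inequality, relative to the Shafarevich map, for all projective manifolds with infinite fundamental group. As applications, we bound the canonical volume of $X$ by the second plurigenus, and we obtain a version of Kawamata's product formula for each single plurigenus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section*{Introduction}

All varieties are complex. A projective manifold $X$ of dimension $n\geq 1$ has \emph{generically large fundamental group} if, over a very general point of $X$, the universal cover contains no compact analytic subset of positive dimension. Examples are varieties of maximal Albanese dimension, compact quotients of bounded domains, and all manifolds that are generically finite over one of these. The \emph{volume} of a divisor $L$ on $X$ is
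$$
\vol(L):=\limsup_{k\to\infty}\frac{h^0(X,kL)}{k^n/n!}.
$$
It extends to $\QQ$-divisors by homogeneity, is positive exactly for big $L$, and equals $L^n$ for nef $L$. We write $P_m(X):=h^0(X,mK_X)$.

In dimension one, the condition on the fundamental group says that the genus is positive. Riemann's inequality then gives $h^0(K_X+L)\geq \deg L$. In higher dimension, Koll\'ar~\cite{Kol93,Kol95} and Takayama~\cite{Tak99} proved that $h^0(K_X+L)\geq 1$ for every big $L$. Their bound does not see the size of $L$, which leaves the following question.

\begin{problem}\label{prob}
Find the largest constant $c_n\geq 0$ such that $h^0(X,K_X+L)\geq c_n\vol(L)$ for every big divisor $L$ on every $n$-dimensional projective manifold with generically large fundamental group.
\end{problem}

Abelian varieties show that $c_n\leq 1/n!$. Our first theorem says that they are extremal.

\begin{introthm}\label{thm:abs}
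Let $X$ be an $n$-dimensional projective manifold with generically large fundamental group, and let $A$ be a big $\QQ$-divisor on $X$. Then
$$
h^0(X,K_X+\lceil A\rceil)\geq \frac{\vol(A)}{n!}.
$$
In particular, $c_n=1/n!$.
\end{introthm}

We deduce it from a statement about arbitrary fundamental groups. By Campana~\cite{Cam94} and Koll\'ar~\cite{Kol93}, a projective manifold has, after a modification, a fibration whose very general fibers are the maximal subvarieties with finite image in the fundamental group. The base has positive dimension exactly when the group is infinite. The same holds for every quotient of the fundamental group. We call these maps \emph{Shafarevich fibrations}, see Section~\ref{sec:shaf}. Below, $\cJ(D)$ is the multiplier ideal of $D$.

\begin{introthm}\label{thm:rel}
Let $f\colon Y\to S$ be a Shafarevich fibration with general fiber $F$, and let $d=\dim S\geq 1$. Let $L$ be a divisor on $Y$ with
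$$
L\equiv f^*A+M+D,
$$
where $A$ is a big $\QQ$-divisor on $S$, $M$ is a nef $\QQ$-divisor with $M|_F$ big, and $D$ is an effective $\QQ$-divisor. Then
$$
h^0\bigl(Y,\cO_Y(K_Y+L)\otimes\cJ(D)\bigr)\geq h^0\bigl(F,\cO_F(K_F+L|_F)\otimes\cJ(D|_F)\bigr)\cdot\frac{\vol(A)}{d!}.
$$
\end{introthm}

If $F$ is a point, the condition on $M|_F$ is empty. Equality holds when $Y=S\times F$ with $S$ abelian, $D=0$, and $A$ and $M$ come from ample divisors on the two factors.

We now place these results among earlier ones and draw some consequences. After that we explain the proof.

\subsection*{Non-vanishing theorems}
Koll\'ar proved non-vanishing under the assumption that the \emph{algebraic} fundamental group is generically large. He produces a section on a finite \'etale cover and descends by multiplicativity of the Euler characteristic. For $X$ of general type he obtained $P_2(X)\geq 1$ and $P_4(X)\geq 2$. Takayama~\cite{Tak99} treated the topological fundamental group by means of $L^2$-sections on the universal cover and Atiyah's index theorem~\cite{Ati76}. The underlying $L^2$-theory was extended to coherent sheaves in~\cite{CD01,Eys00}. For the growth of Seshadri constants in finite covers, see~\cite{DD19}.

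For nef divisors on surfaces, Theorem~\ref{thm:abs} follows from the Riemann--Roch formula, since $X$ is not ruled. In dimension at least three we have not found the inequality in the literature, even for ample divisors on varieties of maximal Albanese dimension.

\subsection*{Clifford--Severi inequalities}
For varieties of maximal Albanese dimension, the constant $n!$ is familiar from estimates in the opposite direction. Following Pardini's proof of the Severi inequality~\cite{Par05}, Barja~\cite{Bar15} and Zhang~\cite{Zha14} showed that $\vol(K_X)\geq 2\,n!\,\chi(K_X)$, and Barja bounded the number of sections of a general twist of a nef line bundle from above by its volume divided by $n!$. These results generalize Clifford's theorem, and their proofs use the multiplication maps of the Albanese variety. Theorem~\ref{thm:abs} is the corresponding generalization of Riemann's theorem.

\subsection*{Consequences and their limits}
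Taking $A=(m-1)K_X$ in Theorem~\ref{thm:abs} shows that on our varieties a single small plurigenus controls the volume.

\begin{introcor}\label{cor:pluri}
Let $X$ be an $n$-dimensional projective manifold of general type with generically large fundamental group. Then
$$
P_m(X)\geq (m-1)^n\,\frac{\vol(K_X)}{n!}\qquad\text{for all } m\geq 2.
$$
In particular $\vol(K_X)\leq n!\,P_2(X)$, and for fixed $n$ and $P_2$ these manifolds form a birationally bounded family.
\end{introcor}

Kawamata~\cite{Kaw07} bounded the canonical volume of the total space of a fibration from below by those of base and fiber. Over a base with generically large fundamental group, Theorem~\ref{thm:rel} gives such a bound in each degree. Kawamata's inequality for these fibrations is the limit $m\to\infty$.

\begin{introcor}\label{cor:prod}
Let $X$ be as in Corollary~\ref{cor:pluri}, and let $f\colon Y\to X$ be a fibration whose general fiber $F$ is of general type. Then
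$$
P_m(Y)\geq P_m(F)\cdot(m-1)^n\,\frac{\vol(K_X)}{n!}\qquad\text{for all } m\geq 2.
$$
\end{introcor}

In Corollary~\ref{cor:pluri}, one cannot replace $P_2$ by $\chi(K_X)$. Ein and Lazarsfeld~\cite{EL97} found threefolds of general type and maximal Albanese dimension with $\chi(K_X)=0$, and their \'etale covers have unbounded volume. It is also not enough that $\pi_1(X)$ be infinite: multiply a curve of large genus by a threefold of general type with $P_2=0$, see~\cite{IF00}.

Theorem~\ref{thm:abs} passes to $\QQ$-Cartier $\QQ$-divisors on a normal variety whose resolution has generically large fundamental group, since sections push forward. Largeness of the fundamental group of the \emph{smooth locus} does not suffice. Indeed, let $X$ be the quotient by $\pm1$ of a principally polarized abelian variety of dimension at least two. Linearize a symmetric theta bundle so that its section is anti-invariant. It then descends to an ample Weil divisor on $X$ without sections, while $K_X\equiv 0$.

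\subsection*{The proof of Theorems~\ref{thm:abs} and~\ref{thm:rel}}
Let us describe the case where $L$ is ample and $f$ is the identity. Let $N$ be a line bundle slightly smaller than $kL$, with $k$ large. We want to show that $K_X+L$ has at least $k^{-n}$ times as many sections as $N$.

To do so, we take $k$-th roots of leading terms. If a section $t$ of $N$ has leading monomial $z^\beta$ at a point, then the weight $|t|^{-2/k}$ leads to a section of $K_X+L$ with leading monomial $z^{\lfloor\beta/k\rfloor}$. The map $\beta\mapsto\lfloor\beta/k\rfloor$ is $k^n$ to one. The construction needs an additional isolated pole at the point. On the universal cover, Takayama's method supplies such a pole at an arbitrarily small cost in curvature.

The difficulty is that Atiyah's theorem only computes von Neumann dimensions, which require $\pi_1$-invariant data. Leading terms at one point of the cover are not invariant, and poles along a whole orbit cost as much curvature as a pole on $X$ itself. We therefore expand sections along a sparse \emph{random} subset of an orbit, whose distribution is invariant. We truncate the poles to have compact support, so that they can be placed at all chosen points at no further cost. The expected number of leading terms then computes the von Neumann dimension, and the density of the random set drops out of the comparison.

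Counting sections by leading monomials is the idea behind Okounkov bodies~\cite{Oko96,LM09}. The degeneration to a monomial weight is in the spirit of~\cite{DK01,dFEM04}. The dimension of random subspaces is the one used for measured equivalence relations, see~\cite{Gab02}.

\subsection*{Other approaches and remaining questions}
If the algebraic fundamental group is generically large, one can replace the random set by a single point on a suitable finite cover. Our argument needs no finite quotients or linear representations. It also needs no holomorphic convexity of the cover, which can fail for large fundamental groups~\cite{OAI26}.

We do not determine the cases of equality in Theorem~\ref{thm:abs}. Nor do we decide whether $P_2(X)\geq 2$ always holds in Corollary~\ref{cor:pluri}. We only see that an exception has $\vol(K_X)\leq n!$, so that the exceptions are birationally bounded in each dimension.

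\subsection*{Structure of the paper}
Part~\ref{part:cover} takes place on the cover. Sections~\ref{sec:shaf} and~\ref{sec:L2} collect the background, Sections~\ref{sec:poles} to~\ref{sec:random} provide the three tools, and Section~\ref{sec:compare} combines them. In Part~\ref{part:base} we derive the theorems and the corollaries.

\tableofcontents

\part{Sections on the cover}\label{part:cover}

\section{Shafarevich fibrations}\label{sec:shaf}

A \emph{fibration} is a surjective morphism of projective manifolds with connected fibers. A point is \emph{very general} if it avoids a given countable union of proper closed subvarieties.

\begin{definition}\label{def:shaf}
A fibration $f\colon Y\to S$ is a \emph{Shafarevich fibration} if there is a connected unramified Galois cover $\pi\colon\tY\to Y$ with the following property. For very general $s\in S$, every connected component $\tF$ of $\pi^{-1}(f^{-1}(s))$ is compact, and contains every compact irreducible analytic subset of $\tY$ that meets it. We denote the Galois group by $\Gamma$.
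\end{definition}

If $\dim S\geq 1$, then $\tY$ is not compact, so $\Gamma$ is infinite.

\begin{example}\label{ex:large}
Let $X$ have generically large fundamental group, with universal cover $\widetilde X$. Then every fibration $Y\to X$, in particular the identity, is a Shafarevich fibration for $\tY=Y\times_X\widetilde X$. Indeed, the image in $\widetilde X$ of a compact irreducible analytic set meeting $\tF$ must be a point.
\end{example}

\begin{example}
Let $f\colon Y\to S$ be a holomorphic model of the Shafarevich map of~\cite{Cam94,Kol93} for a quotient $\Gamma$ of $\pi_1(Y)$. Thus a subvariety through a very general point is contracted by $f$ if and only if the fundamental group of its normalization has finite image in $\Gamma$. Then $f$ satisfies Definition~\ref{def:shaf}.

Compactness of $\tF$ is clear. Let $Z\subseteq Y$ be the image of a compact irreducible set meeting $\tF$, and let $Z_1$ be a resolution of the part of $Z$ over the regular values of $f$. Then $Z_1\times_SY\to Z_1$ is a fiber bundle with a section. The fundamental groups of the fiber and of the section have finite image in $\Gamma$, and the first is normal. Hence that of the total space has finite image too. The total space dominates a subvariety of $Y$ containing $Z$ and a very general fiber. This subvariety again has finite image in $\Gamma$, so $f$ contracts it.
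\end{example}

\begin{remark}\label{rem:birat}
Let $f'\colon Y'\to S'$ be a fibration that dominates a Shafarevich fibration $f$ through birational morphisms $Y'\to Y$ and $S'\to S$. Then $f'$ is a Shafarevich fibration for the pulled back cover. This is seen by projecting compact analytic sets to $\tY$.
\end{remark}

\section{$L^2$-sections and the index theorem}\label{sec:L2}

Let $Y$ be a projective manifold of dimension $n$, and let $\tY\to Y$ be a connected Galois cover with group $\Gamma$. We use the same symbols for bundles, metrics and functions on $Y$ and for their pullbacks. A K\"ahler form on $Y$ becomes a complete one on $\tY$. We put $dd^c=\frac{i}{2\pi}\partial\delbar$.

For a line bundle $P$ on $Y$, let $H^0_{(2)}(\tY,P)$ be the space of holomorphic sections that are square-integrable for smooth metrics coming from $Y$. By the mean value inequality, such sections are bounded and tend to zero at infinity. Fix a relatively compact fundamental domain $Y_0$, and let $p_\gamma$ be multiplication by the indicator function of $\gamma Y_0$. A closed invariant space $V$ of $L^2$-sections, with orthogonal projection $\Pi_V$, has the \emph{von Neumann dimension}
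$$
\dim_\Gamma V:=\tr(p_1\Pi_Vp_1).
$$
For $V=H^0_{(2)}(\tY,P)$ this is the integral of the Bergman kernel over $Y_0$, so it is finite.

We use the following form of the $L^2$-existence theorem~\cite[Thm.~5.1]{Dem82}.

\begin{theorem}\label{thm:dem}
Let $\omega$ be a K\"ahler form on $Y$. Let $h$ be a singular Hermitian metric on a line bundle $L$ over $\tY$, not necessarily invariant, whose curvature current is at least $\varepsilon\omega$ for some $\varepsilon>0$. Let $\eta$ be a $\delbar$-closed $L$-valued $(n,j)$-form with $j\geq 1$ and $\|\eta\|_h<\infty$. Then $\eta=\delbar v$ for some $v$ with $\|v\|_h\leq C(\varepsilon)\|\eta\|_h$.
\end{theorem}

A \emph{fractional boundary} is a $\QQ$-divisor $\Delta=\sum a_i\Delta_i$ with simple normal crossing support and $0\leq a_i<1$. We choose defining sections $\sigma_i$ and smooth metrics $h_i$ on $\cO_Y(\Delta_i)$, and set
$$
\varphi_\Delta:=\sum a_i\log|\sigma_i|^2_{h_i},\qquad \vartheta_\Delta:=\sum a_ic_1(h_i).
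$$
Then $\varphi_\Delta$ is bounded above, $e^{-\varphi_\Delta}$ is integrable on $Y$, and $\vartheta_\Delta+dd^c\varphi_\Delta\geq 0$.

The next lemma is known, see~\cite{Kol95,Tak99,CD01}. We recall the argument.

\begin{lemma}\label{le:index}
Let $L\equiv H+\Delta$ be a divisor on $Y$, with $H$ an ample $\QQ$-divisor and $\Delta$ a fractional boundary. Then
$$
\dim_\Gamma H^0_{(2)}(\tY,K_Y+L)=h^0(Y,K_Y+L).
$$
\end{lemma}

\begin{proof}
Choose a K\"ahler form $\omega\in c_1(H)$ and a smooth metric $h_L$ with curvature $\omega+\vartheta_\Delta$. Atiyah's theorem~\cite{Ati76} says that the alternating sum of the von Neumann dimensions of the spaces of $L^2$-harmonic $L$-valued $(n,j)$-forms on $\tY$ is $\chi(Y,K_Y+L)$. This number equals $h^0(Y,K_Y+L)$ by Kawamata--Viehweg vanishing. It remains to show that a harmonic form $\eta$ with $j\geq 1$ is zero.

Local elliptic estimates give $\sum_\gamma\sup_{\gamma Y_0}|\eta|^2<\infty$. Hence $\eta$ is square-integrable also for $h=h_Le^{-\varphi_\Delta}$. By Theorem~\ref{thm:dem}, $\eta=\delbar v$ with $v$ square-integrable for $h$, and therefore for $h_L$. Since the metric is complete, $\|\eta\|^2=\langle v,\delbar^*\eta\rangle=0$.
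\end{proof}

\section{Poles with compact support}\label{sec:poles}

From now on $f\colon Y\to S$ is a Shafarevich fibration with $d=\dim S\geq 1$. Let $s$ be a very general regular value, $\tF$ a component as in Definition~\ref{def:shaf}, and $z=(z_1,\ldots,z_d)$ coordinates centered at $s$. The construction of sections in the following proof is Takayama's~\cite{Tak99}, see also the account in~\cite[Sec.~8]{Bra21}. What we add is the truncation.

\begin{lemma}\label{le:pole}
Let $\omega$ be a K\"ahler form on $Y$ and $T>0$. There is a function $\psi\colon\tY\to[-\infty,\infty)$ such that
\begin{enumerate}
\item $\psi$ has compact support, and is finite and continuous outside $\tF$;
\item $dd^c\psi\geq-\omega/2$;
\item $\psi\leq T\log|z|^2+O(1)$ near $\tF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sufficiently ample line bundle $P$ on $Y$ with a positively curved metric $h_P$, and put $\cH=H^0_{(2)}(\tY,P)$. Apply Theorem~\ref{thm:dem} with a cut-off logarithmic pole in coordinate balls of a fixed size. This gives a constant $C$ such that every $y\in\tY$ admits $\sigma\in\cH$ with $|\sigma(y)|=1$ and $\|\sigma\|\leq C$. So the evaluation functionals $\mathrm{ev}_y$, defined using unit vectors in the fibers of $P$, have norm at least $1/C$. They tend weakly to zero as $y\to\infty$.

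Choose $\varepsilon>0$ with $\varepsilon c_1(h_P)\leq\omega/2$ and an integer $j\geq T/\varepsilon$. Let $\cH_j\subseteq\cH$ consist of the sections vanishing to order $j$ along $\tF$. It has finite codimension because $\tF$ is compact. Let $Z$ be its common zero set. For $y\in Z$, the functional $\mathrm{ev}_y$ lies in the finite-dimensional space $(\cH/\cH_j)^*$, where weak convergence implies norm convergence. Hence $Z$ is compact.

By Definition~\ref{def:shaf}, the components of $Z$ that meet $\tF$ lie in $\tF$. Thus there are a compact neighbourhood $Q$ of $\tF$ and finitely many $\sigma_i\in\cH_j$ whose common zero set in $Q$ is $\tF$. Put
$$
\psi_0:=\varepsilon\log\sum_i|\sigma_i|^2+C',
$$
with $C'$ so large that $\psi_0>0$ on $\partial Q$. This function satisfies (2) and (3), and tends to $-\infty$ at infinity. Define $\psi:=\psi_0$ on $Q$ and $\psi:=\max(\psi_0,0)$ outside $Q$. The two formulas agree near $\partial Q$, and a maximum of two functions satisfying (2) again satisfies (2).
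\end{proof}

\section{Roots of leading terms}\label{sec:roots}

Fix $w=(w_1,\ldots,w_d)\in[1,2]^d$ with entries linearly independent over $\QQ$. Order $\NN^d$ by declaring $\alpha\prec\beta$ if $\langle w,\alpha\rangle<\langle w,\beta\rangle$. Each element has finitely many predecessors. For a germ $u=\sum u_\mu z^\mu$ at $0\in\CC^d$, scalar or vector-valued, the \emph{leading exponent} $\nu(u)$ is the smallest $\mu$ with $u_\mu\neq0$. We put $\nu(0)=\infty$. Integer parts of vectors are taken in each coordinate.

\begin{lemma}\label{le:high}
Let $k\geq 1$ and $T=2d+1$. Let $u$ and $g\neq0$ be vector-valued germs with $\nu(g)\succeq\beta$. If $|u|^2|g|^{-2/k}|z|^{-2T}$ is integrable near $0$, then $\nu(u)\succ\lfloor\beta/k\rfloor$.
\end{lemma}

\begin{proof}
Assume $u\neq0$. On the polydisc $\{|z_i|<\varrho^{w_i}\}$ with $\varrho$ small, we have $|g|\leq C\varrho^{\langle w,\beta\rangle}$ and $|z|\leq C\varrho$. By orthogonality of monomials, the integral of $|u|^2$ over it is at least $c\varrho^{2\langle w,\nu(u)\rangle+2\sum w_i}$. The weighted integral stays bounded as $\varrho\to0$, so
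$$
\langle w,\nu(u)\rangle\geq\frac{\langle w,\beta\rangle}{k}+T-\sum w_i\geq\langle w,\lfloor\beta/k\rfloor\rangle+1.\qedhere
$$
\end{proof}

Without the isolated pole, the exponent $\lfloor\beta/k\rfloor$ does occur. We derive this from the theorem of Ohsawa and Takegoshi~\cite{OT87}. It states that, for a bounded pseudoconvex domain and a plurisubharmonic weight on it, every holomorphic function of finite weighted $L^2$-norm on a hyperplane section extends to one of finite weighted $L^2$-norm on the domain.

\begin{lemma}\label{le:root}
Let $g$ be a scalar germ with $\nu(g)=\beta$, let $k\geq1$, and put $\alpha=\lfloor\beta/k\rfloor$. There is a germ $p$ with leading term $z^\alpha$ such that $|p|^2|g|^{-2/k}$ is integrable near $0$.
\end{lemma}

\begin{proof}
Choose a vector $a$ of positive integers such that
$$
\mu\succ\beta\ \Rightarrow\ \langle a,\mu\rangle>\langle a,\beta\rangle,
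\qquad
\mu\prec\alpha\ \Rightarrow\ \langle a,\mu\rangle<\langle a,\alpha\rangle .
$$
A multiple of a rational vector close to $w$ will do, since for vectors near $w$ only finitely many $\mu$ need to be checked. Write $\tau^az=(\tau^{a_1}z_1,\ldots,\tau^{a_d}z_d)$. For small $\varrho$, the function
$$
G(z,\tau):=\tau^{-\langle a,\beta\rangle}g(\tau^az)
$$
is holomorphic on $\Omega=\{|z_i|<1,\ |\tau|<\varrho\}$, and $G(z,0)$ is a nonzero multiple of $z^\beta$.

Since $\alpha_i+1>\beta_i/k$ for all $i$, the function $|z^\alpha|^2|z^\beta|^{-2/k}$ is integrable on the unit polydisc. By Ohsawa--Takegoshi there is a holomorphic function $R$ on $\Omega$ with
$$
R(z,0)=z^\alpha,\qquad\int_\Omega|R|^2|G|^{-2/k}<\infty .
$$
The circle acts on $\Omega$ by $\lambda\cdot(z,\tau)=(\lambda^az,\lambda^{-1}\tau)$ and preserves $|G|$. We average $R$ against the character $\lambda^{-\langle a,\alpha\rangle}$, which keeps both properties. Afterwards
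$$
R(z,\tau)=z^\alpha+\sum_{\langle a,\mu\rangle>\langle a,\alpha\rangle}p_\mu\, z^\mu\tau^{\langle a,\mu-\alpha\rangle}.
$$
By Fubini's theorem, there is $\tau\neq0$ for which $|R(\cdot,\tau)|^2|G(\cdot,\tau)|^{-2/k}$ is integrable. Put $p(z):=\tau^{\langle a,\alpha\rangle}R(\tau^{-a}z,\tau)=z^\alpha+\sum p_\mu z^\mu$. A linear change of variables shows that $|p|^2|g|^{-2/k}$ is integrable near $0$. By the choice of $a$, no $\mu\prec\alpha$ occurs in $p$.
\end{proof}

\section{Expansions along a random set of fibers}\label{sec:random}

Let $\Theta=[0,1]^\Gamma$ with the product of Lebesgue measures. The group $\Gamma$ acts by $(\gamma\theta)_{\gamma'}=\theta_{\gamma^{-1}\gamma'}$ and preserves the measure. The following is the usual hard-core construction.

\begin{lemma}\label{le:sparse}
Let $Q\subseteq\tY$ be compact and nonempty. There are subsets $\Lambda(\theta)\subseteq\Gamma$, measurable in $\theta$ and almost surely nonempty, such that $\Lambda(\gamma\theta)=\gamma\Lambda(\theta)$ and the sets $\gamma Q$ with $\gamma\in\Lambda(\theta)$ are pairwise disjoint.
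\end{lemma}

\begin{proof}
The set $B=\{\gamma;\ \gamma Q\cap Q\neq\emptyset\}$ is finite and symmetric. Let $\Lambda(\theta)$ consist of those $\gamma$ with $\theta_\gamma<\theta_{\gamma b}$ for all $b\in B\setminus\{1\}$. Equivariance and disjointness are immediate. As $\Gamma$ is infinite, there are infinitely many $\gamma_i$ with pairwise disjoint sets $\gamma_iB$. The events $\gamma_i\in\Lambda(\theta)$ are independent and have probability $1/|B|$, so almost surely one of them occurs.
\end{proof}

We consider two kinds of Hilbert spaces with $\Gamma$-action: the $L^2$-sections of a bundle on $\tY$, and $\ell^2(\Gamma,\CC^R)$. Each is the orthogonal sum of the images of projections $p_\gamma$ that are permuted by $\Gamma$. In the second case $p_\gamma$ is the projection to the $\gamma$-th summand.

A \emph{random operator} between such spaces is a weakly measurable family of bounded operators with $J(\gamma\theta)=\gamma J(\theta)\gamma^{-1}$. A \emph{random subspace} $E$ is a family of closed subspaces whose projections form a random operator. Put
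$$
\dim_\Gamma E:=\int_\Theta\tr\bigl(p_1\Pi_{E(\theta)}p_1\bigr)\,d\theta .
$$
For constant families this is the dimension of Section~\ref{sec:L2}.

\begin{lemma}\label{le:rank}
Let $E$ be a random subspace and $\Phi$ a random operator. Then
$$
\dim_\Gamma E=\dim_\Gamma(E\cap\ker\Phi)+\dim_\Gamma\overline{\Phi(E)}.
$$
\end{lemma}

\begin{proof}
Let $J$ be the partial isometry in the polar decomposition of $\Phi\Pi_E$. It is the strong limit of $\Phi\Pi_E(\Pi_E\Phi^*\Phi\Pi_E+1/j)^{-1/2}$ as $j\to\infty$, so it is a random operator. The operator $J^*J$ projects onto the orthogonal complement of $E\cap\ker\Phi$ in $E$, and $JJ^*$ projects onto $\overline{\Phi(E)}$. In terms of Hilbert--Schmidt norms, equivariance and invariance of the measure give
$$
\int\tr(p_1J^*Jp_1)=\sum_\gamma\int\|p_\gamma Jp_1\|^2=\sum_\gamma\int\|p_1Jp_{\gamma^{-1}}\|^2=\int\tr(p_1JJ^*p_1).\qedhere
$$
\end{proof}

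Let $U$ be a small coordinate ball around $s$, and let $\tU$ be the component of $\pi^{-1}(f^{-1}(U))$ containing $\tF$. Since $f^{-1}(U)$ deformation retracts onto $F=f^{-1}(s)$, the map $\tU\to f^{-1}(U)$ is a finite cover. Call its degree $\ell$. The induced map $q\colon\tU\to U$ is a proper submersion with connected fibers $\tF_z$.

Let $P$ be a line bundle on $Y$. A \emph{frame} of $P$ is a list of sections $e_1,\ldots,e_R$ over $\tU$ that restricts to a basis of $H^0(\tF_z,P)$ for every $z$. We always assume that $q$ and the frames extend to a slightly larger ball. A section over $\tU$ is then $\sum u_i(z)e_i$ for a holomorphic map $u\colon U\to\CC^R$, and its $L^2$-norm on $\tF_z$ is uniformly comparable to $|u(z)|$.

For $t\in H^0_{(2)}(\tY,P)$ and $\gamma\in\Gamma$, let $t^\gamma\colon U\to\CC^R$ represent the restriction of $\gamma^{-1}\cdot t$ to $\tU$. This is the expansion of $t$ along $\gamma\tF$.

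\begin{proposition}\label{prop:count}
Let $P$ have a frame of length $R$, put $V=H^0_{(2)}(\tY,P)$, and let $\Lambda$ be as in Lemma~\ref{le:sparse}. There are measurable functions $m^P_\alpha\colon\Theta\to[0,R]$, for $\alpha\in\NN^d$, such that
$$
\dim_\Gamma V=\int_\Theta\sum_\alpha m^P_\alpha(\theta)\,d\theta
$$
and the following hold.
\begin{enumerate}
\item If $m^P_\alpha(\theta)>0$, then $1\in\Lambda(\theta)$, and there is $t\in V$ with $\nu(t^1)=\alpha$ and $\nu(t^\gamma)\succeq\alpha$ for all $\gamma\in\Lambda(\theta)$.
\item Suppose that $1\in\Lambda(\theta)$, and that for each standard basis vector $\epsilon_i$ of $\CC^R$ there is $t\in V$ such that $t^1$ has leading term $z^\alpha\epsilon_i$ and $\nu(t^\gamma)\succ\alpha$ for all $\gamma\in\Lambda(\theta)\setminus\{1\}$. Then $m^P_\alpha(\theta)=R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\Phi_\alpha(\theta)\colon V\to\ell^2(\Gamma,\CC^R)$ as follows. The $\gamma$-th entry of $\Phi_\alpha(\theta)t$ is the coefficient of $z^\alpha$ in $t^\gamma$ if $\gamma\in\Lambda(\theta)$, and zero otherwise. The translates of $\tU$ overlap at most $\ell$ times, so $\Phi_\alpha(\theta)$ is bounded by the Cauchy estimates. Extended by zero on $V^\perp$, it is a random operator. Put
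$$
V_\alpha:=V\cap\bigcap_{\mu\prec\alpha}\ker\Phi_\mu,\qquad E_\alpha:=\overline{\Phi_\alpha(V_\alpha)},\qquad m^P_\alpha:=\tr(p_1\Pi_{E_\alpha}p_1).
$$
Repeated use of Lemma~\ref{le:rank} gives
$$
\dim_\Gamma V=\dim_\Gamma V_\alpha+\sum_{\mu\prec\alpha}\dim_\Gamma E_\mu .
$$
If $\Lambda(\theta)\neq\emptyset$, then $\bigcap_\alpha V_\alpha(\theta)=0$, because $\tY$ is connected. Since $\dim_\Gamma V$ is finite, dominated convergence shows that $\dim_\Gamma V_\alpha\to0$ as $\alpha\to\infty$. This proves the formula.

If $m^P_\alpha(\theta)>0$, then $p_1$ does not vanish on $\Phi_\alpha(V_\alpha)$, which is (1). Under the hypothesis of (2), $E_\alpha(\theta)$ contains the image of $p_1$, so the trace is $R$.
\end{proof}

\section{Comparison of dimensions}\label{sec:compare}

\begin{proposition}\label{prop:main}
Let $f\colon Y\to S$ be a Shafarevich fibration with $d=\dim S\geq1$ and general fiber $F$. Let $L\equiv f^*A+H+\Delta$ be a divisor on $Y$, where $A$ and $H$ are ample $\QQ$-divisors on $S$ and $Y$, and $\Delta$ is a fractional boundary. Then
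$$
h^0(Y,K_Y+L)\geq h^0(F,K_F+L|_F)\cdot\frac{A^d}{d!}.
$$
\end{proposition}

\begin{proof}
Put $r=h^0(F,K_F+L|_F)$, and assume $r>0$. Fix an ample divisor $H_0$ on $Y$ with $r_0:=h^0(F,K_F+H_0|_F)>0$.

\smallskip
\emph{Step 1: frames.}
Choose $s$ very general, such that $f$ is smooth and $\Delta$ has relative simple normal crossings over a neighbourhood of $s$. On each fiber $\tF_z$, the bundles $K_Y+L$ and $K_Y+H_0$ have no higher cohomology, by Kawamata--Viehweg vanishing. The Euler characteristic is multiplicative in \'etale covers, so they have $\ell r$ and $\ell r_0$ independent sections there. By base change, after shrinking $U$, they have frames $e_1,\ldots,e_{\ell r}$ and $b_1,\ldots,b_{\ell r_0}$.

We claim that there are $k_0$ and $C$ such that
\begin{equation}\label{eq:fiber}
\int_{\tF_z}\Bigl|\sum x_ib_i\Bigr|^{-2/k}e^{-\varphi_\Delta}\leq C\,|x|^{-2/k}
\end{equation}
for all $k\geq k_0$, $z\in U$ and $0\neq x\in\CC^{\ell r_0}$. We may assume $|x|=1$. Since $\Delta$ has relative normal crossings and coefficients below one, the integrals of $e^{-\kappa\varphi_\Delta}$ over the fibers are bounded for some $\kappa>1$. The sections $\sum x_ib_i|_{\tF_z}$ with $|x|=1$ and $z\in\overline U$ form a compact family of nonzero sections on connected manifolds. Hence the integrals of $|\sum x_ib_i|^{-2\delta}$ are bounded for some $\delta>0$, by the semicontinuity theorem~\cite[Thm.~0.2]{DK01}. H\"older's inequality now gives~\eqref{eq:fiber} for $k\geq\kappa/((\kappa-1)\delta)$.

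\smallskip
\emph{Step 2: metrics and the random set.}
Let $k\geq k_0$ be so large and divisible that $kA$ is integral and $H_k:=H-\frac1k(K_Y+H_0)$ is ample. Put
$$
N:=K_Y+H_0+kf^*A,\qquad\text{so that}\qquad L\equiv\tfrac1kN+H_k+\Delta .
$$
Trivializing $kA$ near $\overline U$ makes the $b_i$ a frame of $N$. Choose a K\"ahler form $\omega\in c_1(H_k)$ and smooth metrics $h_N$ and $h_L$ with
$$
c_1(h_L)=\tfrac1kc_1(h_N)+\omega+\vartheta_\Delta .
$$
Let $\psi$ be given by Lemma~\ref{le:pole} for $\omega$ and $T=2d+1$, and let $\Lambda$ be given by Lemma~\ref{le:sparse} for $Q=\supp\psi$. The summands of
$$
\Psi_\theta:=\sum_{\gamma\in\Lambda(\theta)}\psi\circ\gamma^{-1}
$$
have disjoint supports, and these form a locally finite family. So $\Psi_\theta$ is bounded above, is locally bounded outside $\Lambda(\theta)\cdot\tF$, and satisfies $dd^c\Psi_\theta\geq-\omega/2$. We apply Proposition~\ref{prop:count} to $N$ and to $K_Y+L$, with this same $\Lambda$.

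\smallskip
\emph{Step 3: if $m^N_\beta(\theta)>0$ and $\alpha=\lfloor\beta/k\rfloor$, then $m^{K_Y+L}_\alpha(\theta)=\ell r$.}
By Proposition~\ref{prop:count}(1), we have $1\in\Lambda(\theta)$, and there is $t\in H^0_{(2)}(\tY,N)$ with $\nu(t^1)=\beta$ and $\nu(t^\gamma)\succeq\beta$ for all $\gamma\in\Lambda(\theta)$. On $L$ over $\tY$ consider the singular metric
$$
h=h_Le^{-\varphi},\qquad\varphi:=\tfrac1k\log|t|^2_{h_N}+\varphi_\Delta+\Psi_\theta .
$$
Its curvature is at least $\omega/2$. The section $t$ is bounded, so $\varphi$ is bounded above.

Some component $g$ of the vector $t^1$ has $\nu(g)=\beta$. Let $p$ be the germ that Lemma~\ref{le:root} attaches to $g$. Choose a ball $U'\subseteq U$ around $0$ on which $p$ is defined and $|p|^2|g|^{-2/k}$ is integrable. Let $\chi$ be a smooth function with compact support in $U'$, equal to $1$ near $0$. Fix $i$, and regard $\chi p\,e_i$ as a smooth $L$-valued $(n,0)$-form on $\tY$, with compact support in $\tU$.

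The form $\eta:=\delbar(\chi p\,e_i)$ is supported in a compact set lying over $U'\setminus\{0\}$, where $\Psi_\theta$ is bounded. Integrating first over the fibers and using~\eqref{eq:fiber}, we get
$$
\|\eta\|_h^2\leq C\int_{U'}|p|^2|t^1|^{-2/k}\leq C\int_{U'}|p|^2|g|^{-2/k}<\infty .
$$
Theorem~\ref{thm:dem} gives $v$ with $\delbar v=\eta$ and $\|v\|_h<\infty$. Since $\varphi$ is bounded above,
$$
u:=\chi p\,e_i-v\in H^0_{(2)}(\tY,K_Y+L).
$$

Let $\gamma\in\Lambda(\theta)$. The form $v$ is holomorphic near $\gamma\tF$, so it has an expansion $v^\gamma$ there. On this neighbourhood $e^{-\varphi}\geq c\,|t^\gamma|^{-2/k}|z|^{-2T}$. Thus $|v^\gamma|^2|t^\gamma|^{-2/k}|z|^{-2T}$ is integrable near $0$, and Lemma~\ref{le:high} yields $\nu(v^\gamma)\succ\alpha$.

For $\gamma=1$ we conclude that $u^1=p\,\epsilon_i-v^1$ has leading term $z^\alpha\epsilon_i$. For $\gamma\neq1$, the fiber $\gamma\tF$ differs from $\tF$, because $\gamma Q\cap Q=\emptyset$. Hence it is disjoint from $\tU$, and $u^\gamma=-v^\gamma$ has leading exponent $\succ\alpha$. As $i$ was arbitrary, Proposition~\ref{prop:count}(2) proves the assertion of this step.

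\smallskip
\emph{Step 4: counting.}
Each $\alpha$ equals $\lfloor\beta/k\rfloor$ for exactly $k^d$ exponents $\beta$, and $m^N_\beta\leq\ell r_0$. So Step 3 shows that for every $\theta$,
$$
\sum_\beta m^N_\beta(\theta)\leq k^d\,\frac{r_0}{r}\sum_\alpha m^{K_Y+L}_\alpha(\theta).
$$
We integrate over $\Theta$. Lemma~\ref{le:index} applies to both sides, since $H_0+kf^*A$ and $H+f^*A$ are ample. The result is
$$
h^0(Y,K_Y+L)\geq\frac{r}{r_0k^d}\,h^0(Y,K_Y+H_0+kf^*A).
$$
The sheaf $f_*\cO_Y(K_Y+H_0)$ has rank $r_0$, and $A$ is ample. Therefore the last $h^0$ equals $r_0k^dA^d/d!+O(k^{d-1})$. Letting $k\to\infty$ finishes the proof.
\end{proof}

\part{Adjoint systems and plurigenera}\label{part:base}

\section{Proof of Theorems~\ref{thm:abs} and~\ref{thm:rel}}

It remains to pass from big divisors to ample ones.

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Fix a small rational $\varepsilon>0$. By Fujita's approximation theorem~\cite[Thm.~11.4.4]{Laz04}, there is a smooth modification $S'\to S$ on which the pullback of $A$ is numerically equivalent to $A_1+E$, where $A_1$ is ample, $E$ is effective, and $A_1^d\geq\vol(A)-\varepsilon$.

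Let $\mu\colon Y'\to Y$ be a smooth modification on which $f$ induces a fibration $f'\colon Y'\to S'$. The $\QQ$-divisor $M':=\varepsilon f'^*A_1+\mu^*M$ is nef. Its top self-intersection is at least $\varepsilon^dA_1^d\cdot(M|_F)^{\dim F}>0$, so it is big. By Kodaira's lemma, after a further modification there is an effective $\QQ$-divisor $G$ such that $H:=M'-\delta G$ is ample for all small rational $\delta>0$, and such that
$$
D':=\mu^*D+f'^*E+\delta G
$$
has simple normal crossing support together with the exceptional locus of $\mu$. We take $\delta$ so small that $\lfloor D'\rfloor=\lfloor\mu^*D+f'^*E\rfloor$. Put $L':=\mu^*L-\lfloor D'\rfloor$ and $\Delta:=D'-\lfloor D'\rfloor$. Then
$$
L'\equiv f'^*\bigl((1-\varepsilon)A_1\bigr)+H+\Delta .
$$
By Remark~\ref{rem:birat}, Proposition~\ref{prop:main} applies to $f'$. If $F'$ is its general fiber, we obtain
$$
h^0(Y',K_{Y'}+L')\geq h^0(F',K_{F'}+L'|_{F'})\cdot\frac{(1-\varepsilon)^d(\vol(A)-\varepsilon)}{d!}.
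$$

By definition, $\cJ(D)=\mu_*\cO_{Y'}(K_{Y'/Y}-\lfloor\mu^*D\rfloor)$. Since $\lfloor D'\rfloor\geq\lfloor\mu^*D\rfloor$, the left side is at most $h^0(Y,\cO_Y(K_Y+L)\otimes\cJ(D))$. On the other hand, $F'$ does not meet $f'^*E$, and $F'\to F$ is a log resolution of $D|_F$. So the first factor on the right equals $h^0(F,\cO_F(K_F+L|_F)\otimes\cJ(D|_F))$. Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
The identity of $X$ is a Shafarevich fibration by Example~\ref{ex:large}. Apply Theorem~\ref{thm:rel} with $L=\lceil A\rceil$, $M=0$ and $D=\lceil A\rceil-A$. The general fiber is a point outside $D$, so it contributes the factor $1$. This proves the inequality. An ample divisor $L$ on an abelian variety has exactly $L^n/n!$ independent sections, so $c_n=1/n!$.
\end{proof}

\section{Bounds for plurigenera}

\begin{proof}[Proof of Corollary~\ref{cor:pluri}]
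The inequality is Theorem~\ref{thm:abs} for $A=(m-1)K_X$. Varieties of general type of fixed dimension and bounded volume are birationally bounded~\cite[Cor.~1.2]{HM06}, which gives the last claim.
\end{proof}

For Corollary~\ref{cor:prod} we use two results of Viehweg~\cite[Le.~7.3, Thm.~III]{Vie83}. Call a divisor on $Y$ \emph{$f$-exceptional} if its image in $X$ has codimension at least two. First, $f$ has a smooth birational model on which every $f$-exceptional divisor is exceptional over the original total space. Second, the sheaf $f_*\cO_Y(mK_{Y/X})$ is weakly positive. That is, for an ample divisor $H$ on $X$ and $a\geq1$, there is $b\geq1$ such that the reflexive hull of its $ab$-th symmetric power, twisted by $bH$, is generically generated by global sections.

\begin{proof}[Proof of Corollary~\ref{cor:prod}]
We may assume $P_m(F)>0$. The statement is birational, so by the first result we may also assume that $h^0(Y,mK_Y+E)=P_m(Y)$ for every effective $f$-exceptional divisor $E$.

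Fix $H$ and a large $a$, and take $b$ as above. The sheaf $f_*\cO_Y(mK_{Y/X})$ is locally free outside a subset of codimension two. Multiplication of sections therefore gives an effective $f$-exceptional divisor $E$ and a linear subsystem of
$$
\bigl|\,ab\,(mK_{Y/X}+E)+bf^*H\,\bigr|
$$
with the following property. Over a dense open subset $X_1\subseteq X$, its base ideal is $\mathfrak b^{ab}$, where $\mathfrak b$ is the relative base ideal of $mK_Y$. Let $G$ be a general member, and put
$$
L:=(m-1)K_Y+E,\quad D_1:=\frac{m-1}{abm}\,G+\frac1mE,\quad A_1:=(m-1)K_X-\frac{m-1}{am}\,H .
$$
Then $L\equiv f^*A_1+D_1$. After shrinking $X_1$ so that it avoids $f(E)$, we have
$$
\cJ(D_1)=\cJ\bigl(\mathfrak b^{(m-1)/m}\bigr)\supseteq\mathfrak b
$$
over $X_1$, by~\cite[Prop.~9.2.26, 9.2.32]{Laz04}.

Since $F$ is of general type, $L|_F$ is big. Hence $L\equiv M_0+D_0-f^*H'$ with $M_0$ ample, $D_0$ effective, and $H'$ ample on $X$. For a small rational $\delta>0$, a convex combination of the two expressions gives $L\equiv f^*A+\delta M_0+D$, where
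$$
A=(1-\delta)A_1-\delta H',\qquad D=(1-\delta)D_1+\delta D_0 .
$$
Here $A$ is big and $\cJ(D)\supseteq\cJ(D_1)$. Multiplier ideals restrict to general fibers~\cite[Thm.~9.5.35]{Laz04}, so $\cJ(D|_F)$ contains the base ideal of $|mK_F|$. By Example~\ref{ex:large}, Theorem~\ref{thm:rel} applies, and yields
$$
P_m(Y)=h^0(Y,K_Y+L)\geq P_m(F)\cdot\frac{\vol(A)}{n!}.
$$
Let first $\delta\to0$ and then $a\to\infty$. By continuity of the volume, $\vol(A)$ tends to $(m-1)^n\vol(K_X)$.
\end{proof}

\end{document}
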